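\documentclass[a4paper,reqno]{amsart}
\usepackage[text={5.6in,8.4in},centering]{geometry}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\def\om{\omega}\def\Om{\Omega}\def\eps{\varepsilon}\def\lam{\lambda}
\def\DR{\mathbb R}\def\DZ{\mathbb Z}\def\DT{\mathbb T}\def\DP{\mathbb P}\def\DE{\mathbb E}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cK{\mathcal K}\def\cN{\mathcal N}\def\cS{\mathcal S}\def\cW{\mathcal W}
\def\B{\mathrm B}\def\one{\mathbf 1}
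\def\USR{\textbf{\textup{(USR)}}}\def\DIV{\textbf{\textup{(DIV)}}}
\def\EQD{\textbf{\textup{(EQD)}}}\def\FCR{\textbf{\textup{(FCR)}}}
\def\be{\begin{equation}}\def\ee{\end{equation}}

\begin{document}
\title[Poisson statistics for generic deterministic operators]
{Poisson level statistics\\ for generic deterministic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Anderson localization implies Poisson level statistics for lattice Schr\"odinger operators with generic deterministic potentials. The result covers quasi-periodic potentials with almost any frequencies on a torus of dimension at least two, in any lattice dimension, as well as Diophantine skew shifts. The hull is almost any element of a Gaussian ensemble of smooth or analytic functions, and the coupling need not be large. The exponential law of level spacings holds for an individual operator. On the circle, the Poisson law fails for almost all frequencies.
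\end{abstract}
\maketitle

\section{Introduction. Formulation of the results.}

This paper is about the local distribution of the eigenvalues of the operators
$$
(H(v,\om)\psi)(x)=\sum_{y:\,\|y-x\|_1=1}\psi(y)+v(T^x\om)\psi(x),\qquad x\in\DZ^d .
$$
Here $T$ is an action of $\DZ^d$ on the torus $\Om=\DT^\nu$ preserving the Haar measure $\DP$, and $v:\Om\to\DR$ is the \emph{hull}. The coupling constant is included in $v$.

For random potentials, Molchanov \cite{Mol81} and Minami \cite{Min96} proved that in the localized regime the rescaled eigenvalues converge to a Poisson process. Germinet and Klopp \cite{GK14,Kl13} obtained the exponential law for the spacings of a typical sample. In the Anderson model, the reason is that the spectrum of a large cube is close to a superposition of many independent spectra of smaller cubes.

Localization is also known for many deterministic potentials; see \cite{BG00,BGS01,B05a,JLS20} for analytic hulls. Chulaevsky \cite{C11} proved it for generic smooth hulls by placing a probability measure on the space of hulls, and Chulaevsky and Sodin \cite{CS19} extended this approach to stationary Gaussian ensembles. Much less is known about level statistics. Once the hull is fixed, the whole potential is determined by $\nu$ real numbers, so distant cubes are far from independent. The Minami-type bounds of \cite{C11,C14,C22} control very small spacings, but they carry large volume factors and do not reach the scale of the mean spacing. Kr\"uger studied the microscopic concentration of eigenvalues for the skew shift \cite{Kr12b}, and found skew-shift CMV matrices for which localization coexists with non-Poisson statistics \cite{Kr12a}. To our knowledge, no Poisson limit theorem is available for a quasi-periodic or skew-shift Schr\"odinger operator with a smooth hull.

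\medskip
\textbf{Our main result}, Theorem \ref{thm:main}, says that for almost every hull the statistics is Poisson wherever localization holds. It uses only the qualitative fact of localization, so it can be combined with any of the known localization theorems. Several unconditional statements obtained in this way are collected in Theorem \ref{thm:appl}. Theorem \ref{thm:sharp} shows that our arithmetic threshold is sharp.

The closest precedent for the mechanism is the work of Sinai \cite{Sin91} and Major \cite{Maj92}, who obtained the Poisson law for lattice points in a thin strip along a random curve. Their curves are not of class $\cC^2$ and carry fresh randomness at every small scale. Our hulls may be entire functions, and the eigenvalues depend upon them in a nonlinear and nonlocal way.

\subsection{Requirements for the dynamical system}

We use the max-norm $\|\cdot\|$ on lattices and the max-distance on $\Om$. Throughout,
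$$
\B_L=\{x\in\DZ^d:\|x\|\le L\},\qquad N=|\B_L|=(2L+1)^d .
$$
In the following conditions $A\ge1$, $\kappa\in(0,1]$ and $c,C>0$ are constants. The first two, slow returns and polynomial divergence, are taken from \cite{C11}.

\smallskip\noindent
\USR: $\dist(T^x\om,\om)\ge c\|x\|^{-A}$ for all $\om$ and all $x\ne0$.

\smallskip\noindent
\DIV: $\dist(T^x\om,T^x\om')\le C(1+\|x\|)^{A}\dist(\om,\om')$ for all $x,\om,\om'$.

\smallskip\noindent
We add equidistribution with a rate, and a bound on the frequency of close returns.

\smallskip\noindent
\EQD: $\big|N^{-1}\sum_{x\in\B_L}\phi(T^x\om)-\int\phi\,d\DP\big|\le CL^{-\kappa}\Lip\phi$ for all $\om$, $L$ and Lipschitz $\phi$.

\smallskip\noindent
\FCR: $\sum_{0<\|x\|\le L}\DP\{\om:\dist(T^x\om,\om)\le r\}\le CL^dr^{1+\kappa}$ for all $L$ and $r\in(0,1]$.

\smallskip
We check in Section \ref{sec:examples} that all four conditions hold for a rotation $T^x\om=\om+\sum_ix_i\alpha_i$ whose frequencies $\alpha_i\in\DT^\nu$ satisfy
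\be\label{eq:dioph}
\dist(T^x0,0)\ge c\|x\|^{-A_0}\ \text{ with }A_0<d,\qquad
\max_i\dist(\langle n,\alpha_i\rangle,\DZ)\ge c\|n\|^{-C}
\ee
for all nonzero $x\in\DZ^d$, $n\in\DZ^\nu$. If $\nu\ge2$, almost all frequencies do. The conditions also hold for the skew shift $T(\om_1,\om_2)=(\om_1+\alpha,\om_2+\om_1)$ with any Diophantine $\alpha$.

\subsection{Ensembles of hulls}

Let $\cC=\cC^1(\Om,\DR)$, with the norm $\|v\|_\cC=\|v\|_\infty+\Lip v$. The functions $e_n(\om)=\cos2\pi\langle n,\om\rangle+\sin2\pi\langle n,\om\rangle$ form an orthonormal basis of $L^2(\Om)$. Fix any $w\in\cC$ and set
\be\label{eq:ensemble}
v=w+\sum_{n\in\DZ^\nu}\sigma_n\theta_ne_n ,
\ee
where $\theta_n$ are IID standard Gaussian variables and, for some $\beta\ge1$,
\be\label{eq:sigma}
\sigma_n\ge e^{-C(1+\|n\|)^\beta},\qquad \sum_n(1+\|n\|)\sigma_n<\infty .
\ee
Let $\mu$ be the law of $v$ on $\cC$ and $\DE$ the corresponding expectation. Since $\beta$ is arbitrary, the samples can be finitely smooth, analytic or entire, and they can be arbitrarily small perturbations of $w$. This class of ensembles is invariant under $v\mapsto gv$, $g>0$.

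\subsection{Spectral notions}

Let $H_\Lambda$ be the Dirichlet restriction of $H$ to $\Lambda\subset\DZ^d$, and let $E_1\le\dots\le E_N$ be the eigenvalues of $H_{\B_L}(v,\om)$. The density of states $\cN_v$ is the $\DP$-average of the spectral measure of $H(v,\om)$ at the site $0$. For ergodic $T$, it is the almost sure weak limit of $N^{-1}\sum_j\delta_{E_j}$, and it has no atoms \cite{DS84}.

We say that $v$ is \emph{localized in} $I$ if, for $\DP$-a.e.\ $\om$, the spectral subspace of $H(v,\om)$ corresponding to $I$ is spanned by exponentially decaying eigenfunctions. No uniformity of the decay is assumed.

For an integrable Borel function $f:\DR\to[0,1]$, put
$$
\Phi_L(\om,E)=\prod_{j=1}^N\big(1-f(N(E_j-E))\big).
$$
Averages of $\Phi_L$ are generating functionals of the point process $\{N(E_j-E)\}_j$. For a Poisson process of intensity $\rho$, this functional equals $\exp(-\rho\int f)$.

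\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $d\ge1$, $\nu\ge2$, and let $T$ satisfy \USR, \DIV, \EQD\ and \FCR. For $\mu$-a.e.\ hull $v$, the following holds in every bounded open interval $I$ in which $v$ is localized. All limits are taken as $L\to\infty$.
\begin{enumerate}[\rm(A)]
\item $\cN_v$ is absolutely continuous on $I$. Denote its density by $\rho$.
\item For $\DP$-a.e.\ $\om$, every Borel set $I'\subset I$ and every $f$,
$$
\int_{I'}\Phi_L(\om,E)\,dE\longrightarrow\int_{I'}e^{-\rho(E)\int f}\,dE .
$$
\item For $\DP$-a.e.\ $\om$ and every $s>0$,
$$
\frac1N\,\#\big\{j:\ E_j,E_{j+1}\in I,\ \ N\cN_v([E_j,E_{j+1}])>s\big\}\longrightarrow\cN_v(I)\,e^{-s}.
$$
\item For every $f$,
$$
\int_I\Big|\int_\Om\Phi_L(\om,E)\,d\DP(\om)-e^{-\rho(E)\int f}\Big|\,dE\longrightarrow0 .
$$
\end{enumerate}
\end{theorem}

None of these statements involves an average over the hull. Assertions (B) and (C) concern a single operator: its spectrum seen from a random energy is Poisson, and its unfolded spacings are exponentially distributed. Assertion (D) is the analog of Minami's theorem, where the energy is fixed and the phase is random. We prove it in the mean with respect to $E$, not for each $E$.

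\begin{theorem}\label{thm:sharp}
Let $d,\nu\ge1$, and let $T$ be an ergodic rotation satisfying \USR\ and
\be\label{eq:well}
\liminf_{\|x\|\to\infty}\|x\|^d\dist(T^x0,0)=0 .
\ee
For $\mu$-a.e.\ $v$ there is a sequence of radii $L\to\infty$ along which
$$
N^{-1}\#\{j:\ E_j,E_{j+1}\in I,\ \ N(E_{j+1}-E_j)>s\}\longrightarrow0
$$
for every bounded open interval $I$ in which $v$ is localized, $\DP$-a.e.\ $\om$ and every $s>0$.
\end{theorem}

Thus the threshold $d$ for the exponent $A_0$ in \eqref{eq:dioph} cannot be raised. For $\nu=1$, almost every rotation satisfies the hypotheses of Theorem \ref{thm:sharp}, by the Khintchine--Groshev theorem. Consequently, \emph{for typical frequencies and hulls, the localized spectrum of a quasi-periodic operator has Poisson statistics if and only if $\nu\ge2$}, whatever the lattice dimension.

Call $v$ \emph{Poissonian} if it is localized in $\DR$ and (A)--(D) hold in every bounded open interval.

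\begin{theorem}\label{thm:appl}
Let $\nu\ge2$.
\begin{enumerate}[\rm(A)]
\item Fix a rotation satisfying \eqref{eq:dioph}. Let $w=0$, and let $\sigma_n=(1+\|n\|)^{-a}$ with $a>\nu+1$, or $\sigma_n=e^{-\|n\|^a}$ with $0<a<1/(A_0+1)$. Then the $\mu$-probability that $gv$ is Poissonian tends to $1$ as $g\to\infty$.
\item Let $d=1$ and let the samples of $\mu$ be real analytic. For $\mu$-a.e.\ $v$ and Lebesgue-a.e.\ $g\ge g_0(v)$, the hull $gv$ is Poissonian for almost every rotation.
\item Let the samples of $\mu$ be real analytic. Consider either rotations with any $d$, or skew shifts of $\DT^2$. For $\mu$-a.e.\ $v$, every $\eps>0$ and Lebesgue-a.e.\ $g\ge g_0(v,\eps)$, the hull $gv$ is Poissonian for all frequencies outside a set of measure at most $\eps$.
\end{enumerate}
\end{theorem}

\noindent\textbf{\textit{Plan of the proof.}}
\begin{enumerate}
\item We vary the hull only by trigonometric polynomials. A polynomial of degree $(\ln1/\delta)^C$ suffices to move one localized eigenvalue while hardly affecting a few others whose phase points are $\delta$-close to its own. Such variations are affordable even in an analytic ensemble (Section \ref{sec:test}).
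\item All but a small fraction of the localized eigenvalues have the form $\lam(v,T^x\om)$, where $\lam$ is one of finitely many continuous functions on compact sets. Two eigenvalues whose phase points are at distance $r$ are $s$-close with probability at most $s\,r^{-1-o(1)}$. Condition \FCR\ makes this singularity summable along an orbit (Section \ref{sec:branches}).
\item Any fixed number of eigenvalues with separated phase points have a Lipschitz joint density, after a cutoff (Section \ref{sec:density}). This replaces independence.
\item A variance estimate then shows that the factorial moments in windows of size $1/N$ agree with those in much larger windows, which are computed by equidistribution (Section \ref{sec:poisson}).
\end{enumerate}

\section{Test polynomials and a Wegner-type bound}\label{sec:test}

In this section we use only \USR\ and \DIV. Put
$$
b=(4A+9)\beta+1,\qquad R(\delta)=(\ln1/\delta)^2,\qquad Q(\delta)=e^{(\ln1/\delta)^b},\qquad\gamma(\ell)=e^{-(\ln\ell)^b}.
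$$
The symbol $O(\delta^\infty)$ stands for a quantity bounded by $C_n\delta^n$ for every $n$, and $O(L^{-\infty})$ has a similar meaning.

\subsection{Gaussian conditioning}

For a real trigonometric polynomial $p=\sum c_ne_n$ let $\|p\|_\mu^2=\sum c_n^2/\sigma_n^2$. By \eqref{eq:sigma}, $\|p\|_\cC\le C\|p\|_\mu$ and, as $\delta\to0$,
\be\label{eq:cost}
\deg p\le(\ln1/\delta)^{4A+9},\quad\|p\|_\infty\le\delta^{-C}\quad\Longrightarrow\quad\|p\|_\mu\le Q(\delta)^{o(1)} .
\ee
If $\cW$ is a finite-dimensional space of such polynomials, then $v=v^\perp+t$, where $t$ is a standard Gaussian vector in $(\cW,\|\cdot\|_\mu)$ independent of $v^\perp$. In particular, for $p\neq0$ and Borel $S\subset\cC$,
\be\label{eq:line}
\mu(S)\le\|p\|_\mu\,\sup_{v\in\cC}\mes\{t\in\DR:\ v+tp\in S\}.
\ee

\subsection{Construction of the test polynomials}

\begin{definition}
Let $Z\subset\Om$ be a finite set divided into \emph{clusters}, each consisting of one point or of two points at distance less than $\delta$. We call $Z$ \emph{$\delta$-admissible} if
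$$
\dist(T^yu,u')\ge\delta\qquad\text{for all }u,u'\in Z,\ \|y\|\le R(\delta),
$$
except when $y=0$ and $u,u'$ lie in the same cluster.
\end{definition}

\begin{lemma}\label{lem:peak}
Fix $m$, let $\delta$ be small enough, and write $R=R(\delta)$. Let $Z$ be $\delta$-admissible, $|Z|\le m$, and let $\mathfrak c$ be a cluster. There is a trigonometric polynomial $P_{\mathfrak c}$ and, if $\mathfrak c=\{z,z'\}$ is a pair, a second one $P^*_{\mathfrak c}$, such that
$$
0\le P_{\mathfrak c}\le1,\qquad P_{\mathfrak c}\ge\delta^{3m}\text{ on }\mathfrak c,\qquad
P^*_{\mathfrak c}(z)=0,\qquad P^*_{\mathfrak c}(z')\ge\delta^{3m}\dist(z,z').
$$
Each $p\in\{P_{\mathfrak c},P_{\mathfrak c}^*\}$ has degree at most $(\ln1/\delta)^{4A+9}-1$ and satisfies $\|p\|_\cC\le1/\delta$. Moreover,
\be\label{eq:negl}
|p(T^yu)|\le e^{-R},\qquad|p(T^yu)-p(T^yu')|\le e^{-R}\dist(u,u')
\ee
whenever $\|y\|\le R$ and $u,u'$ lie in a cluster $\mathfrak c'$ with $(y,\mathfrak c')\ne(0,\mathfrak c)$.
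\end{lemma}

\begin{proof}
The polynomial $h(\om)=\nu^{-1}\sum_i\sin^2\pi\om_i$ has degree one, and
$$
4\nu^{-1}\dist(\om,0)^2\le h(\om)\le\min\{1,\pi^2\dist(\om,0)^2\}.
$$
Let $z$ be the first point of $\mathfrak c$, $a=R^{-A-1}$ and $n=\lceil R^{2A+4}\rceil$. Consider the points $T^yu$ with $u\in Z$, $\|y\|\le R$ and $(y,u)\notin\{0\}\times\mathfrak c$. Let $U$ be the set of those lying within $3a$ of $z$. By \USR, each $u$ contributes at most one point, so $|U|\le m$. Set
$$
P_{\mathfrak c}(\om)=(1-h(\om-z))^n\prod_{\om'\in U}h(\om-\om'),\qquad
P_{\mathfrak c}^*(\om)=\pm P_{\mathfrak c}(\om)\sin2\pi(\om_i-z_i).
$$
Here $i$ is a coordinate realizing $\dist(z,z')$, and the sign makes $P^*_{\mathfrak c}(z')$ positive. By admissibility, on $\mathfrak c$ we have
$$
P_{\mathfrak c}\ge(1-\pi^2\delta^2)^n(4\delta^2/\nu)^m\ge\delta^{3m}.
$$
The degrees are at most $n+m+1$, and the $\cC$-norms are at most $C(n+m)$.

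Both polynomials vanish on $U$. Since $na^2\ge R^2$, they and their gradients are $O(e^{-R^2/\nu})$ outside the ball of radius $a$ about $z$. This proves the first bound in \eqref{eq:negl}. For the second, \DIV\ gives $\dist(T^yu,T^yu')\le CR^A\dist(u,u')<a$. Hence either both points belong to $U$, or the segment joining them stays outside that ball.
\end{proof}

\subsection{Absence of strong resonances}

For an integer $q\ge1$, let $\cS_q$ be the set of real unit vectors $\psi\in\ell^2(\DZ^d)$ with
$$
\psi(0)\ge1/q,\qquad|\psi(y)|\le qe^{-\|y\|/q}\quad(y\in\DZ^d).
$$
It is compact. We will often use the following identity: if $\psi,\psi'$ are real eigenfunctions for the potentials $V,V'$, with eigenvalues $\lam,\lam'$, then
\be\label{eq:identity}
(\lam'-\lam)\langle\psi,\psi'\rangle=\sum_y(V'(y)-V(y))\psi(y)\psi'(y).
\ee

\begin{lemma}[Wegner-type bound]\label{lem:wegner}
Fix $q$. Uniformly in $z\in\Om$, the $\mu$-probability that $H(v,z)$ has an eigenpair $(\lam,\psi)$ with $\psi\in\cS_q$ and
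$$
\dist\big(\lam,\spec H_{\B_\ell\setminus\{0\}}(v,z)\big)\le\gamma(\ell)
$$
is at most $\gamma(\ell)^{1-o(1)}$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
The set of such $(v,z)$ is closed, by compactness of $\cS_q$. By \USR, the set $\{z\}$ is $1/\ell$-admissible for large $\ell$. Take $P=P_{\{z\}}$ from Lemma \ref{lem:peak} and put
$$
p(\om)=P(\om)\big(C_1\ell^{2A}h(\om-z)-1\big).
$$
If $C_1$ is large, then \USR\ gives $p(T^yz)\ge0$ for $0<\|y\|\le\ell$. Hence the ordered eigenvalues $\lam_j(t)$ of $H_{\B_\ell\setminus\{0\}}(v+tp,z)$ are nondecreasing in $t$. On the other hand, $p(z)\le-\ell^{-3}$. By \eqref{eq:negl} and the exponential decay, all $\psi,\psi'\in\cS_q$ satisfy
$$
\sum_yp(T^yz)\psi(y)\psi'(y)\le-q^{-2}\ell^{-3}+O(\ell^{-\infty})\le-\ell^{-4}.
$$

Cover $\cS_q$ by finitely many sets of diameter at most $1$. Within each of them, $\langle\psi,\psi'\rangle\ge1/2$. Suppose that the event occurs for $v+tp$ and $v+t'p$, $t<t'$, with eigenfunctions in the same set and with the same index $j$ of the nearby eigenvalue. By \eqref{eq:identity},
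$$
-2\gamma(\ell)\le\lam_j(t')-\lam_j(t)-2\gamma(\ell)\le\lam'-\lam\le-\ell^{-4}(t'-t).
$$
So the event occurs on a set of $t$ of measure at most $C_q\ell^{d+4}\gamma(\ell)$. Now apply \eqref{eq:cost} and \eqref{eq:line}, noting that $Q(1/\ell)=1/\gamma(\ell)$.
\end{proof}

\begin{cor}\label{cor:G}
There is a $T$-invariant Borel set $\cG\subset\cC\times\Om$ of full $\mu\times\DP$-measure on which the following holds.
\begin{enumerate}[\rm(A)]
\item If $\lam$ has an exponentially decaying eigenfunction not vanishing at $0$, then for all large $\ell$
\be\label{eq:NR}
\dist\big(\lam,\spec H_{\B_\ell\setminus\{0\}}\big)\ge\gamma(\ell).
\ee
\item No eigenvalue has two linearly independent exponentially decaying eigenfunctions.
\end{enumerate}
\end{cor}

\begin{proof}
By the Borel--Cantelli lemma, (A) holds on a Borel set of full measure. Let $\cG$ be the intersection of its translates. Suppose that (B) fails at a point of $\cG$. After a translation, one exponentially decaying eigenfunction is nonzero at $0$, and another, with the same eigenvalue $\lam$, vanishes at $0$. Restricting the latter to $\B_\ell\setminus\{0\}$ shows that the distance in \eqref{eq:NR} is exponentially small in $\ell$. This contradicts (A). (Compare \cite{KM06}.)
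\end{proof}

By interlacing, \eqref{eq:NR} implies that
\be\label{eq:gap}
H_{\B_\ell}\text{ has at most one eigenvalue, with multiplicity, in }(\lam-\gamma(\ell),\lam+\gamma(\ell)).
\ee

\section{Eigenvalue branches and a Minami-type bound}\label{sec:branches}

In this section $T$ is ergodic and satisfies \USR\ and \DIV. Note that \EQD\ implies ergodicity.

\subsection{Branches}

As in \cite{KN07,GK14}, we label eigenvalues by localization centers. The \emph{center} of a nonzero $\psi\in\ell^2(\DZ^d)$ is the lexicographically first point at which $|\psi|$ is maximal.

\begin{definition}
A \emph{branch} is a compact set $K\subset\cG$ together with an integer $q$ and continuous maps $\lam:K\to\DR$, $\psi:K\to\cS_q$ with the following properties. For every $(v,z)\in K$, the vector $\psi(v,z)$ is an eigenfunction of $H(v,z)$ with center $0$ and eigenvalue $\lam(v,z)$, and \eqref{eq:NR} holds for all $\ell\ge q$.

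We write $K(v)=\{z:(v,z)\in K\}$, and we denote by $\cN_{K,v}$ the image of $\DP|_{K(v)}$ under $\lam(v,\cdot)$.
\end{definition}

Let $\cN_v^{\rm loc}\le\cN_v$ be the part of the density of states carried by exponentially decaying eigenfunctions. If $v$ is localized in $I$, the two measures coincide on $I$.

\begin{lemma}\label{lem:exhaust}
There is a countable family of branches with the following property. For $\mu$-a.e.\ $v$ and every $\eps>0$, it contains branches $K_1,\dots,K_n$ whose eigenvalues lie in pairwise disjoint compact intervals, such that $\cN_v^{\rm loc}-\sum_i\cN_{K_i,v}$ is a nonnegative measure of mass at most $\eps$.
\end{lemma}

\begin{proof}
Let $\cE_q$ be the Borel set of all $(v,z,\lam,\psi)\in\cG\times\DR\times\cS_q$ such that $H(v,z)\psi=\lam\psi$, the center of $\psi$ is $0$, and \eqref{eq:NR} holds for $\ell\ge q$. By Corollary \ref{cor:G}, the fiber of $\cE=\bigcup_q\cE_q$ over $(v,z)\in\cG$ is countable, and it lists each exponentially decaying eigenfunction with center $0$ exactly once, up to a scalar factor. Integrating the counting measures of the fibers against $\mu\times\DP$ gives a Borel measure $\mathfrak M$ on $\cE$; measurability follows from the Lusin--Novikov theorem.

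Write $1=\sum_y\psi(y)^2$ and use the invariance of $\DP$. For $\mu$-a.e.\ $v$ and all Borel $S\subset\DR$, this gives
$$
\int\#\{(\lam,\psi):(v,z,\lam,\psi)\in\cE,\ \lam\in S\}\,d\DP(z)
=\int\sum_{\lam\in S}\psi(0)^2\,d\DP=\cN_v^{\rm loc}(S),
$$
where the middle sum runs over the exponentially decaying eigenfunctions with arbitrary centers. In particular, $\mathfrak M(\cE)\le1$. By inner regularity, for each $j$ there is a compact set $\cK$, contained in some $\cE_q$, with $\mathfrak M(\cE\setminus\cK)<2^{-j}$.

There is $\eps_0>0$ such that distinct points of $\cK$ over the same $(v,z)$ have eigenvalues more than $\eps_0$ apart. Otherwise compactness would give two orthogonal eigenfunctions with the same eigenvalue, contrary to Corollary \ref{cor:G}(B). Choose finitely many disjoint compact intervals $J_i$ of length at most $\eps_0$, such that the union of the sets $\cK\cap\{\lam\in J_i\}$ still has a complement of $\mathfrak M$-measure less than $2^{-j}$. Each of these compact sets projects injectively to $\cC\times\Om$, so it is the graph of a branch. The $\mu$-expectation of the missing mass is less than $2^{-j}$. Hence this mass tends to $0$ almost surely as $j\to\infty$.
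\end{proof}

\begin{lemma}\label{lem:cube}
Let $v$, $\eps$ and $(K_i,\lam_i,\psi_i)$ be as in Lemma \ref{lem:exhaust}, and let $v$ be localized in a bounded open interval $I$. For $\DP$-a.e.\ $\om$ and large $L$, the numbers
$$
\lam_i(v,T^x\om),\qquad T^x\om\in K_i(v),\quad\|x\|\le L-(\ln L)^2,
$$
can be matched injectively with eigenvalues $E_j$ at distance $O(L^{-\infty})$. At most $(\eps+o(1))N$ of the eigenvalues $E_j$ within distance $o(1)$ of $I$ remain unmatched.
\end{lemma}

\begin{proof}
These numbers are eigenvalues of $H(v,\om)$. Their eigenfunctions differ in center or in eigenvalue, so they are orthonormal by Corollary \ref{cor:G}(B). Restricting them to $\B_L$ causes errors $O(L^{-\infty})$, and Lemma \ref{lem:match} provides the matching. By the ergodic theorem, at least $(\cN_v(I)-\eps-o(1))N$ of the numbers lie in $I$. Since $\cN_v$ has no atoms, there are $(\cN_v(I)+o(1))N$ eigenvalues $E_j$ within $o(1)$ of $I$.
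\end{proof}

\subsection{Regularity of a branch}

From now on a branch $K$ is fixed, and constants may depend on it. We equip $\cC\times\Om$ with the distance $\|v-v'\|_\cC+\dist(z,z')$.

For $y\ne0$, the translates by $y$ of the compact sets $\pm\psi(K)$ are disjoint from $\psi(K)$, since the centers differ. For large $\|y\|$ they are almost orthogonal to it. Therefore
\be\label{eq:centers}
\|\psi\pm\psi'(\cdot-y)\|\ge c>0\qquad\text{for all }\psi,\psi'\in\psi(K),\ y\ne0.
\ee
By uniform continuity, there is $r_0>0$ such that the eigenfunctions at two points of $K$ at distance $r\le r_0$ have scalar product at least $1/2$. For such points, \eqref{eq:identity} and \DIV\ give
\be\label{eq:lip}
|\lam(v,z)-\lam(v',z')|\le Cr .
\ee

\begin{lemma}\label{lem:compare}
Let $z,z'\in K(v)$, let $r=\dist(z,z')>0$ be small, and put $\ell=\lceil(\ln1/r)^2\rceil$. Then $\|\psi(v,z)-\psi(v,z')\|\le Cr/\gamma(\ell)$.
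\end{lemma}

\begin{proof}
Let $\phi$ be the restriction of either eigenfunction to $\B_\ell$. By \DIV, \eqref{eq:lip} and the exponential decay, $\|(H_{\B_\ell}(v,z)-\lam(v,z))\phi\|\le Cr$. By \eqref{eq:gap}, both eigenfunctions lie within $Cr/\gamma(\ell)=o(1)$ of the same line. They are unit vectors with scalar product at least $1/2$, and the claim follows.
\end{proof}

\subsection{Pairs of close eigenvalues}

\begin{lemma}[Minami-type bound]\label{lem:minami}
As $r=\dist(z,z')\to0$, uniformly in $z\neq z'$ and $s>0$,
$$
\mu\{v:\ z,z'\in K(v),\ |\lam(v,z)-\lam(v,z')|\le s\}\le s\,r^{-1-o(1)} .
$$
\end{lemma}

\begin{proof}
Let $\delta=\gamma(\lceil(\ln1/r)^2\rceil)$. Then $1/\delta\le Q(\delta)=r^{-o(1)}$. By \USR, the single cluster $\mathfrak c=\{z,z'\}$ is $\delta$-admissible. Let $p=P_{\mathfrak c}^*$. Since $p(z)=0$, the bound \eqref{eq:negl} yields
\be\label{eq:small}
\sum_yp(T^yz)^2\phi(y)^2=O(\delta^\infty)\qquad\text{for all }\phi\in\cS_q .
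\ee

Fix $v$. As $K$ is bounded, the set of $t$ with $z,z'\in K(v+tp)$ is covered by at most $C$ intervals of length $r_0/\|p\|_\cC$. Let $t\ne\tilde t$ be two points of this set in the same interval. For $u\in\mathfrak c$ write $\psi_u=\psi(v+tp,u)$ and $\tilde\psi_u=\psi(v+\tilde tp,u)$. By \eqref{eq:identity},
$$
\frac{\lam(v+\tilde tp,u)-\lam(v+tp,u)}{\tilde t-t}=\frac{X_u}{Y_u},\qquad
X_u=\sum_yp(T^yu)\psi_u(y)\tilde\psi_u(y),
$$
where $Y_u=\langle\psi_u,\tilde\psi_u\rangle\in[1/2,1]$. We have $X_z=O(\delta^\infty)$ by \eqref{eq:small}, and $|Y_{z'}-Y_z|\le Cr/\delta$ by Lemma \ref{lem:compare}. Next,
$$
X_{z'}-X_z=\sum_y\big(p(T^yz')-p(T^yz)\big)(\psi_{z'}\tilde\psi_{z'})(y)
+\sum_yp(T^yz)\big(\psi_{z'}\tilde\psi_{z'}-\psi_z\tilde\psi_z\big)(y).
$$
In the first sum, the term $y=0$ is at least $q^{-2}\delta^6r$. The other terms add up to $O(\delta^\infty)r$: use \eqref{eq:negl} for $\|y\|\le R(\delta)$, and \DIV\ with the exponential decay for $\|y\|>R(\delta)$. The second sum is $O(\delta^\infty)r$ by Lemma \ref{lem:compare}, \eqref{eq:small} and the Cauchy--Schwarz inequality. Hence
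$$
X_{z'}/Y_{z'}-X_z/Y_z\ge\delta^7r .
$$
So the event occurs for $v+tp$ on a set of $t$ of measure at most $Cs/(\delta^7r)$. It remains to apply \eqref{eq:cost} and \eqref{eq:line}.
\end{proof}

\begin{cor}\label{cor:ac}
If $\nu\ge2$, then for $\mu$-a.e.\ $v$ the measure $\cN_{K,v}$ has a density $\rho_{K,v}$.
\end{cor}

\begin{proof}
We use the usual transversality argument, cf.\ \cite{PS96}. Split $\Om$ into finitely many sets of small diameter, and let $\mathfrak m_v$ be the part of $\cN_{K,v}$ coming from one of them. By Lemma \ref{lem:minami} and Fatou's lemma,
$$
\DE\liminf_{n\to\infty}\,n\,(\mathfrak m_v\times\mathfrak m_v)\{|E-E'|\le1/n\}\le\iint\dist(z,z')^{-3/2}\,d\DP\,d\DP<\infty .
$$
Thus, almost surely, the convolutions of $\mathfrak m_v$ with $n\one_{[0,1/n]}$ are bounded in $L^2$ along a subsequence. Hence $\mathfrak m_v$ has an $L^2$ density.
\end{proof}

\section{Joint distribution of several eigenvalues}\label{sec:density}

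\subsection{Scales}

For large $L$ put
\begin{gather*}
\ell=\lceil(\ln L)^2\rceil,\qquad\gamma=\gamma(\ell),\qquad\eta=e^{-\sqrt{\ln L}},\\
\delta_j=\exp\big(-(\ln\ell)^{(b+1)^j}\big),\qquad Q_j=Q(\delta_j),\qquad1\le j\le4 .
\end{gather*}
What matters is that in the chain
\be\label{eq:chain}
\ell,\ \ \gamma^{-1},\ \ \delta_1^{-1},\ \ Q_1,\ \ \delta_2^{-1},\ \ Q_2,\ \ \delta_3^{-1},\ \ Q_3,\ \ \delta_4^{-1},\ \ Q_4,\ \ \eta^{-1},\ \ L
\ee
each term grows faster than any power of the preceding one, and that $R(\delta_j)\le\ell/2$.

\subsection{Extension of a branch}

Let $(v^*,z^*)\in K$, with eigenpair $(\lam^*,\psi^*)$ and with potential $V^*$ on $\B_\ell$. By \eqref{eq:gap} and the decay of $\psi^*$, the operator $H_{\B_\ell}(v^*,z^*)$ has exactly one eigenvalue in $(\lam^*-\gamma,\lam^*+\gamma)$. The corresponding eigenpair is $(\lam^*,\psi^*)+O(L^{-\infty})$.

For potentials $V$ on $\B_\ell$ with $\|V-V^*\|_\infty<\gamma/4$, this eigenvalue continues to a simple eigenvalue $\cF(V)$, at distance at least $\gamma/3$ from the rest of the spectrum. Let $\varphi$ be its unit eigenvector. Analytic perturbation theory gives, with respect to the sup-norm of $V$,
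\be\label{eq:pert}
\frac{\partial\cF}{\partial V(y)}=\varphi(y)^2,\qquad\|D\varphi\|\le C\gamma^{-1},\qquad\|D^i\cF\|\le C\gamma^{1-i}\quad(i=1,2,3).
\ee

If $(v,z)$ is at distance $t<\gamma^2$ from $(v^*,z^*)$, its potential $V$ on $\B_\ell$ satisfies $\|V-V^*\|_\infty\le C\ell^At$. Set $F(v,z)=\cF(V)$. By \eqref{eq:lip}, this value does not depend on the choice of $(v^*,z^*)$. So $F$ is defined on the $\gamma^2$-neighborhood of $K$, it is locally $C\ell^A$-Lipschitz, and
\be\label{eq:Flam}
F=\lam+O(L^{-\infty})\quad\text{on }K.
\ee
If $t\le2\eta$, then
\be\label{eq:near}
|F(v,z)-\lam^*|+\|\varphi(v,z)-\psi^*\|\le\eta^{1/2}.
\ee
Finally, introduce the cutoff
$$
\chi(v,z)=\big(1-\eta^{-1}\dist((v,z),K)\big)_+ .
$$

\begin{lemma}\label{lem:sep}
Let $L$ be large, $\chi(v,z)\chi(v,z')>0$ and $|F(v,z)-F(v,z')|\le2\delta_1$. Then $\dist(T^yz,z')\ge\delta_1$ for $0<\|y\|\le\ell/2$.
\end{lemma}

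\begin{proof}
Let $\psi,\psi'$ be the eigenfunctions at points of $K$ within $\eta$ of $(v,z)$ and $(v,z')$. Suppose that $\dist(T^yz,z')<\delta_1$, and let $\phi$ be the restriction of $\psi'(\cdot-y)$ to $\B_\ell$. By \DIV\ and \eqref{eq:near},
$$
\|(H_{\B_\ell}(v,z)-F(v,z))\phi\|\le C\ell^A\delta_1=o(\gamma).
$$
Therefore $\phi=\pm\varphi(v,z)+o(1)=\pm\psi+o(1)$, contrary to \eqref{eq:centers}.
\end{proof}

\subsection{Density bounds}

Given an admissible set $Z$ with $m$ points, define $\Xi_Z(v)\in\DR^m$ as follows. A cluster $\{z\}$ contributes the coordinate $F(v,z)$. A cluster $\{z,z'\}$ contributes the two coordinates
$$
F(v,z),\qquad\frac{F(v,z')-F(v,z)}{\dist(z,z')} .
$$

\begin{prop}\label{prop:density}
Fix $m$ and $j\le4$, and let $L$ be large. Let $Z$ be $\delta_j$-admissible with $m$ points. Let $\Psi:\cC\to[0,1]$ be $\Lambda$-Lipschitz, $\Lambda\ge1$, and suppose that $\Psi(v)=0$ unless $\dist((v,z),K)\le2\eta$ for all $z\in Z$. Then the image of $\Psi\,d\mu$ under $\Xi_Z$ has a density which is bounded by $Q_j$ and is $\Lambda Q_j$-Lipschitz.
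\end{prop}

\begin{proof}
Write $\delta=\delta_j$ and $R=R(\delta)$. Let $v\in\supp\Psi$ and $\varphi_u=\varphi(v,u)$ for $u\in Z$. By \eqref{eq:near},
\be\label{eq:tail}
\varphi_u(0)\ge\frac1{2q},\qquad\sum_{\|y\|>R}\varphi_u(y)^2=O(\delta^\infty).
\ee
We differentiate $\Xi_Z$ along the $m$ polynomials given by Lemma \ref{lem:peak}. Let $p$ be one of them, attached to a cluster $\mathfrak c$. By \eqref{eq:pert}, \eqref{eq:negl} and \eqref{eq:tail},
$$
\partial_pF(v,u)=\sum_{y\in\B_\ell}\varphi_u(y)^2p(T^yu)=\one_{\mathfrak c}(u)\,\varphi_u(0)^2p(u)+O(\delta^\infty).
$$
For a cluster $\mathfrak c'=\{u,u'\}$ with $r=\dist(u,u')$, the difference $\partial_pF(v,u')-\partial_pF(v,u)$ equals
$$
\sum_y\varphi_{u'}(y)^2\big(p(T^yu')-p(T^yu)\big)+\sum_y(\varphi_{u'}-\varphi_u)(y)\,(\varphi_{u'}+\varphi_u)(y)\,p(T^yu).
$$
Since $r<\delta=o(\gamma^2)$, the same function $\cF$ serves for $u$ and $u'$. Hence $\|\varphi_{u'}-\varphi_u\|\le C\ell^A\gamma^{-1}r\le r/\delta$. Leave out the term $y=0$ if $\mathfrak c'=\mathfrak c$. Then both sums are $O(\delta^\infty)r$. For the first this follows from \eqref{eq:negl}, \DIV\ and \eqref{eq:tail}, and for the second from the Cauchy--Schwarz inequality, \eqref{eq:negl} and \eqref{eq:tail}.

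Thus, up to $O(\delta^\infty)$, the Jacobian matrix is block diagonal. The block of a cluster $\{z\}$ is $\varphi_z(0)^2P_{\mathfrak c}(z)$, and that of a cluster $\{z,z'\}$ is
$$
\begin{pmatrix}\varphi_z(0)^2P_{\mathfrak c}(z)&0\\
O(1/\delta)&\varphi_{z'}(0)^2P^*_{\mathfrak c}(z')/\dist(z,z')\end{pmatrix}.
$$
The diagonal entries are at least $c\delta^{3m}$. So the matrix is invertible, and its inverse has norm at most $\delta^{-C_m}$. In particular, the polynomials span an $m$-dimensional space $\cW$. By \eqref{eq:cost}, the inverse of $D\Xi_Z|_\cW$ has norm at most $Q_j^{o(1)}$ with respect to $\|\cdot\|_\mu$.

By \eqref{eq:pert} and \DIV, the second derivative of $\Xi_Z$ is bounded by $C\ell^A\gamma^{-2}$ on the $\gamma^2/2$-neighborhood of $\supp\Psi$ in $\cC$. For the divided differences, this uses $D^3\cF$ and the Lipschitz constants of the two directions.

Now write $v=v^\perp+t$ with $t\in\cW$. For each $v^\perp$, Lemma \ref{lem:change} applies with the same $\tau$, where $\delta^{-1}\le\tau^{-1}\le Q_j^{o(1)}$. Integration over $v^\perp$ completes the proof.
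\end{proof}

In particular, the upper bound holds for the restriction of $\mu$ to the event that $\chi(v,z)>0$ for all $z\in Z$. To see this, take $\Psi(v)=\prod_{z\in Z}\min\{1,(2-\eta^{-1}\dist((v,z),K))_+\}$.

\section{Poisson limit}\label{sec:poisson}

We now assume all hypotheses of Theorem \ref{thm:main}. Until Section \ref{ssec:final}, the function $f:\DR\to[0,1]$ is fixed, Lipschitz and compactly supported.

\subsection{Factorial moments}

Write $z_x=T^x\om$. Put
$$
W(\om,\om')=N^{-2}\sum\dist(T^x\om,T^{x'}\om')^{-1-\kappa/2},
$$
where the sum runs over $x,x'\in\B_L$ with $T^x\om\ne T^{x'}\om'$. Then
\be\label{eq:W}
\int W(\om,\om)\,d\DP\le C,\qquad\iint W(\om,\om')\,d\DP\,d\DP\le C .
\ee
The first bound follows from \FCR\ by summing over dyadic distances, and the second from $1+\kappa/2<\nu$. Let $\Om_L=\{\om:W(\om,\om)\le(\ln L)^3\}$.

Set $M_0=L^{\kappa/40}$ and $M_1=M_0^8$. For $M_0\le M\le N$ and $x\in\B_L$, define
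$$
u_x^M(\om,E)=\frac MN\,\chi(v,z_x)\,f\big(M(F(v,z_x)-E)\big)\in[0,M/N],
$$
with the value $0$ where $\chi=0$. For $k\ge1$ and $j\in\{2,3\}$, put
$$
S_{k,j}^M=\sum u_{x_1}^M\cdots u_{x_k}^M ,
$$
where the sum runs over the ordered $k$-tuples in $\B_L$ whose phase points are at mutual distances at least $2\delta_j$. The close pairs are counted by
$$
D_j^M=(M/N)^2\,\#\{(x,x'):\ 0<\dist(z_x,z_{x'})<2\delta_j,\ \ u_x^Mu_{x'}^M\ne0\}.
$$

\begin{lemma}\label{lem:moments}
Fix $k\geq1$ and $j\in\{2,3\}$. Let $L$ be large and $\om,\om'\in\Om_L$. The following bounds are uniform in the remaining parameters.
\begin{enumerate}[\rm(A)]
\item $\DE D_j^M\le\delta_j^{\kappa/3}$ and $\DE(S_{k,j}^M)^2\le Q_j^2$.
\item Let $M_0\le M\le M'\le N$ and $Y=S_{k,j}^{M'}-S_{k,j}^M$. Let $\Theta:\cC\to[0,1]$ be $M^{1/2}$-Lipschitz. If $|E-E'|\le\delta_1$ and $W(\om,\om')\le Q_j^3$, then
$$
\big|\DE[\Theta\,Y(\om,E)Y(\om',E')]\big|\le O(\delta_1^\infty)+\iota\,Q_j^{3k+2}M'/N .
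$$
Here $\iota=1$ if the orbit segments $\{T^x\om\}_{x\in\B_L}$, $\{T^x\om'\}_{x\in\B_L}$ intersect and $|E-E'|\le C/M$. Otherwise $\iota=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two points at distance $r<2\delta_j$ form a $\delta_1$-admissible cluster, by \USR. If $u_x^Mu_{x'}^M\ne0$ for such a pair, then $\Xi_Z$ lies in a fixed set of area at most $C/(M^2r)$. By Proposition \ref{prop:density},
$$
\DE D_j^M\le CQ_1\delta_j^{\kappa/2}W(\om,\om)\le\delta_j^{\kappa/3}.
$$

To prove (B), expand the product into a sum over pairs of $k$-tuples, and let $Z$ be the set of phase points of one term. Discard the terms that vanish for all $v$. For each remaining term there is a hull $v$ such that $\chi(v,\cdot)>0$ on $Z$ and the values of $F(v,\cdot)$ on $Z$ differ by at most $\delta_1+C/M\le2\delta_1$. By Lemma \ref{lem:sep},
\be\label{eq:sepZ}
\dist(T^yz,z')\ge\delta_1\qquad\text{for }z,z'\in Z,\ 0<\|y\|\le\ell/2 .
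\ee

\smallskip\noindent\emph{Separated terms.}
Suppose that the two tuples are at distance at least $\delta_{j+1}$ from each other. Then $Z$ consists of $2k$ one-point clusters and is $\delta_{j+1}$-admissible. The function $\Psi=\Theta\prod_{z\in Z}\chi(\cdot,z)$ is $CM^{1/2}$-Lipschitz. Let $\mathfrak p$ be the density given by Proposition \ref{prop:density}. The term equals $\iint\mathfrak p(\xi,\xi')G_E(\xi)G_{E'}(\xi')\,d\xi\,d\xi'$, where
$$
G_E(\xi)=\prod_{i=1}^k\frac{M'}Nf(M'(\xi_i-E))-\prod_{i=1}^k\frac MNf(M(\xi_i-E)).
$$
The function $G_E$ has integral zero, its $L^1$-norm is at most $CN^{-k}$, and its support has diameter at most $C/M$. Since $\mathfrak p$ is $CM^{1/2}Q_{j+1}$-Lipschitz, the term is $O(N^{-2k}Q_{j+1}M^{-1/2})$. There are at most $N^{2k}$ terms, so their sum is $O(\delta_1^\infty)$.

\smallskip\noindent\emph{Remaining terms.}
Join a point of the first tuple to a point of the second if their distance is less than $\delta_j$. Within each tuple the distances are at least $2\delta_j$, so every point has at most one partner. By \eqref{eq:sepZ}, the resulting clusters make $Z$ $\delta_j$-admissible.

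Bound the term by four nonnegative products, in which the two tuples carry scales $M_a,M_b\in\{M,M'\}$. By Proposition \ref{prop:density}, the expectation of each product is at most $Q_j$ times the following factors, one for each cluster:
\begin{itemize}
\item $C/N$ for a point without a partner;
\item $M_aM_bN^{-2}\cdot C/(M_aM_br)=C/(N^2r)$ for a pair at distance $r>0$;
\item $\iota\,M_aM_bN^{-2}\cdot C/\max(M_a,M_b)\le C\iota M'/N^2$ for a point common to both tuples.
\end{itemize}
Sum over the lattice sites, for each of the finitely many patterns of partners. The three factors become $C$, $CW$ and $C\iota M'/N$, where $W=W(\om,\om')$. A pair with $r<\delta_{j+1}$ gives only $C\delta_{j+1}^{\kappa/2}W$. Every remaining term contains such a pair or a common point. Hence these terms add up to at most
$$
CQ_j(1+W)^k\big(\delta_{j+1}^{\kappa/2}+\iota M'/N\big).
$$
In view of \eqref{eq:chain}, this proves (B).

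Finally, the same cluster estimate, applied to all terms of $(S_{k,j}^M)^2$, gives the bound $CQ_j(1+W(\om,\om))^k\le Q_j^2$. This completes the proof of (A).
\end{proof}

\subsection{From small windows to large ones}

Let
$$
\varrho_L(\om,E)=\sum_{x\in\B_L}u_x^{M_0}(\om,E).
$$
The function $M_0\chi f(M_0(F-E))$ is $M_0^3$-Lipschitz on $\cC\times\Om$. Hence $\varrho_L$ is $M_0^3$-Lipschitz in $v$. Fix an integer $B\ge1$ and define two cutoffs:
$$
\Theta=\min\{1,(B+1-\varrho_L)_+\},\qquad\Gamma=\one\{D_3^N=0\}.
$$
Let $S_k$ be the sum of $u_{x_1}^N\cdots u_{x_k}^N$ over \emph{all} ordered $k$-tuples of distinct sites, with $S_0=1$. In order to treat assertions (B) and (D) of Theorem \ref{thm:main} together, we let $\cA$ denote either of two averages:
\begin{enumerate}[\rm(I)]
\item $\cA X=\int_JX(\om,E)\,dE$, where $\om\in\Om_L$ and $J$ is a fixed bounded interval;
\item $\cA X=\int_{\Om_L}X(\om,E)\,d\DP(\om)$, where $E\in\DR$.
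\end{enumerate}

\begin{lemma}\label{lem:average}
For each $k\ge0$, uniformly in $\om$ in case {\rm(I)} and in $E$ in case {\rm(II)},
$$
\DE\,\big|\cA\big[\Theta(\Gamma S_k-\varrho_L^k)\big]\big|=O(\delta_1^\infty).
$$
\end{lemma}

\begin{proof}
Since $D_3^N$ is an integer, $\DE(1-\Gamma)\le\delta_3^{\kappa/3}$. This settles the case $k=0$. Let $k\ge1$ and $j\in\{2,3\}$.

First take $Y=S_{k,j}^N-S_{k,j}^{M_1}$. The weight $\Theta(\om,E)\Theta(\om',E')$ is $M_1^{1/2}$-Lipschitz in $v$, so Lemma \ref{lem:moments}(B) applies. In case (I), divide $J$ into intervals $J'$ with lengths in $[\delta_1/2,\delta_1]$. For each of them,
$$
\DE\Big|\int_{J'}\Theta Y\,dE\Big|^2\le|J'|^2O(\delta_1^\infty)+C|J'|\,Q_j^{3k+2}/M_1=|J'|^2O(\delta_1^\infty).
$$
In case (II), $\iota=0$ for almost every pair $(\om,\om')$. By \eqref{eq:W}, the pairs with $W(\om,\om')>Q_j^3$ have measure at most $CQ_j^{-3}$. By Lemma \ref{lem:moments}(A), they contribute at most $C/Q_j$ to $\DE|\cA[\Theta Y]|^2$. In both cases we obtain $\DE|\cA[\Theta Y]|=O(\delta_1^\infty)$.

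Next, apply Lemma \ref{lem:moments}(B) with weight $1$, $(M,M')=(M_0,M_1)$, $\om=\om'$ and $E=E'$. As $M_1/N\le L^{-4/5}$, we get
$$
\DE|S_{k,j}^{M_1}-S_{k,j}^{M_0}|^2=O(\delta_1^\infty).
$$
Further, $S_{1,j}^{M_0}=\varrho_L$, and for $k\ge2$
$$
0\le\varrho_L^k-S_{k,j}^{M_0}\le k^2\varrho_L^{k-2}\big(D_j^{M_0}+\varrho_LM_0/N\big).
$$
Since $\varrho_L\le B+1$ wherever $\Theta\ne0$, the three estimates combine to give
\be\label{eq:sepmom}
\DE\,\big|\cA\big[\Theta(S_{k,j}^N-\varrho_L^k)\big]\big|=O(\delta_1^\infty),\qquad j=2,3.
\ee

If $\Gamma=1$, then $S_k=S_{k,3}^N$. Therefore
$$
S_{k,2}^N-(1-\Gamma)S_{k,2}^N\le\Gamma S_k\le S_{k,3}^N .
$$
By Lemma \ref{lem:moments}(A) and the Cauchy--Schwarz inequality,
$$
\DE[(1-\Gamma)S_{k,2}^N]\le\delta_3^{\kappa/6}Q_2=O(\delta_1^\infty).
$$
Together with \eqref{eq:sepmom}, this proves the lemma.
\end{proof}

\subsection{Poisson limit for one branch}

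We will use the inequality $|\prod(1-a_i)-\prod(1-a_i')|\le\sum|a_i-a_i'|$, valid for $a_i,a_i'\in[0,1]$. It gives the following \emph{stability property} for a product of $O(N)$ factors $1-c_if(N(\lam_i-E))$ with $c_i\in[0,1]$. In the norm of $L^1(dE)$, the product changes by $O(\eps)$ if we delete $\eps N$ factors, move each $\lam_i$ by at most $\eps/N$, or replace $N$ by $(1+\eps)N$.

\begin{prop}\label{prop:branch}
For $\mu$-a.e.\ $v$, the limits {\rm(B)} and {\rm(D)} of Theorem \ref{thm:main} hold for the given $f$ in every bounded interval, with $\rho$ replaced by $\rho_{K,v}$ and $\Phi_L$ replaced by
$$
\Phi_L^K(\om,E)=\prod_{x\in\B_L:\ z_x\in K(v)}\big(1-f(N(\lam(v,z_x)-E))\big).
$$
\end{prop}

\begin{proof}
Let $L_n=\lceil e^{\sqrt n}\rceil$. Since $L_{n+1}/L_n\to1$, by stability it suffices to take the limits along this sequence. The series $\sum_n(\ln L_n)^{-3}$ converges, so by \eqref{eq:W} almost every $\om$ lies in $\Om_{L_n}$ for all large $n$. The bounds of Lemma \ref{lem:average} are summable as well. By Fubini's theorem, for $\mu$-a.e.\ $v$ and all $k$ and $B$,
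\be\label{eq:as}
\cA\big[\Theta(\Gamma S_k-\varrho_L^k)\big]\longrightarrow0 .
\ee
In case (I), the convergence holds for a.e.\ $\om$ and all $J$ with rational endpoints. In case (II), it holds in $L^1_{\rm loc}(dE)$.

Let $\Pi_L=\prod_x(1-u_x^N)$. By the Bonferroni inequalities, $\Pi_L$ lies between any two consecutive partial sums of $\sum_k(-1)^kS_k/k!$. Hence, for $m\ge B$,
$$
\big|\cA[\Theta(\Gamma\Pi_L-e^{-\varrho_L})]\big|\le\sum_{k\le m+1}\big|\cA[\Theta(\Gamma S_k-\varrho_L^k)]\big|+C\frac{(B+1)^{m+1}}{(m+1)!}.
$$
Letting first $L\to\infty$ and then $m\to\infty$, we see that the left side tends to $0$. The factor $\Gamma$ can be dropped, by \eqref{eq:as} with $k=0$. Since $\int\varrho_L\,dE\le\int f$, we have $\int(1-\Theta)\,dE\le B^{-1}\int f$ for every $\om$. As $B$ is arbitrary, we obtain
\be\label{eq:PiL}
\cA[\Pi_L-e^{-\varrho_L}]\longrightarrow0 .
\ee

It remains to identify the two terms. Since $K$ is closed,
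\be\label{eq:shell}
\DP\{z:\ 0<\dist((v,z),K)<t\}\longrightarrow0\qquad(t\to0).
\ee
Apply the ergodic theorem to these sets for rational $t$. For a.e.\ $\om$, it shows that only $o(N)$ sites $x\in\B_L$ have $\chi(v,z_x)>0$ and $z_x\notin K(v)$. By \eqref{eq:Flam} and stability, $\Pi_L-\Phi_L^K\to0$ in $L^1(dE)$.

By \EQD, uniformly in $\om$ and $E$,
$$
\varrho_L(\om,E)=\int M_0\,\chi(v,z)f\big(M_0(F(v,z)-E)\big)\,d\DP(z)+O(L^{-\kappa}M_0^3).
$$
Both $\varrho_L$ and the integral vanish for $E$ outside a fixed bounded interval. By \eqref{eq:shell}, the contribution of $z\notin K(v)$ tends to $0$ in $L^1(dE)$. By \eqref{eq:Flam}, the contribution of $K(v)$ equals, up to $O(L^{-\infty})$, the convolution of $\rho_{K,v}$ with $M_0f(-M_0\,\cdot)$. Hence $\varrho_L\to\rho_{K,v}\int f$ in $L^1(dE)$.

All these $L^1$-norms are bounded uniformly in $\om$, so both convergences survive integration over $\om$. Also, $\DP(\Om_L)\to1$. Thus \eqref{eq:PiL} gives (D), and it gives (B) for intervals $I'$ with rational endpoints. As $0\le\Phi_L^K\le1$, assertion (B) extends to all bounded Borel sets.
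\end{proof}

\subsection{Level statistics: Proof of Theorem \ref{thm:main}}\label{ssec:final}

Choose a countable set of compactly supported Lipschitz functions $f$ which is $L^1$-dense among the integrable functions $\DR\to[0,1]$. Replacing $f$ by $\tilde f$ changes $\Phi_L$ and $e^{-\rho\int f}$ by at most $\|f-\tilde f\|_1$ in $L^1(dE)$. So it suffices to prove (B) and (D) for this set.

Fix $v$ for which Lemma \ref{lem:exhaust}, Corollary \ref{cor:ac} and Proposition \ref{prop:branch} hold for all these $f$ and all branches of the countable family. This is a set of full measure, and it does not depend on $I$.

\smallskip\noindent\textbf{(A)}
By Lemma \ref{lem:exhaust} and Corollary \ref{cor:ac}, the measure $\cN_v^{\rm loc}$ is a limit in total variation of absolutely continuous measures. It coincides with $\cN_v$ on $I$.

\smallskip\noindent\textbf{(B), (D)}
Given $\eps>0$, take $K_1,\dots,K_n$ from Lemma \ref{lem:exhaust}. By Lemma \ref{lem:cube} and stability, for a.e.\ $\om$,
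$$
\limsup_{L\to\infty}\Big\|\Phi_L-\prod_i\Phi_L^{K_i}\Big\|_{L^1(I)}\le C_f\,\eps,\qquad
\Big\|\rho-\sum_i\rho_{K_i,v}\Big\|_{L^1(I)}\le\eps .
$$
The first norm never exceeds $|I|$, so its $\DP$-average obeys the same asymptotic bound. The branches take values in disjoint compact intervals. Hence $\prod_i\Phi_L^{K_i}-1=\sum_i(\Phi_L^{K_i}-1)$ for large $L$, and the functions $\exp(-\rho_{K_i,v}\int f)$ satisfy the same identity. Apply Proposition \ref{prop:branch} to each branch and let $\eps\to0$.

\smallskip\noindent\textbf{(C)}
We pass from (B) to spacings through the probability of an empty interval; cf.\ \cite{Kl13}. Write $\cN(E)=\cN_v((-\infty,E])$. Let $G_L(s)$ be the measure of the set of $t\in\cN(I)$ such that $[t,t+s/N]$ contains none of the points $\cN(E_j)$.

Substitute $t=\cN(E)$, $dt=\rho(E)\,dE$. At $\cN_v$-a.e.\ $E\in I$ we have $\cN'(E)=\rho(E)\in(0,\infty)$. At such a point, the condition says that there is no eigenvalue in an interval of the form
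$$
\big[E,\ E+(s/\rho(E)+o(1))/N\big].
$$
On the set where $a<s/\rho(E)<a'$, the indicator of this event eventually lies between the values of $\Phi_L$ for $f=\one_{[0,a']}$ and for $f=\one_{[0,a]}$. Partition $\{\rho>0\}$ into Borel subsets of such sets with $a'/a$ arbitrarily close to $1$. Then (B) and dominated convergence give $G_L(s)\to\cN_v(I)e^{-s}$.

On the other hand, let $s_j=N\cN_v([E_j,E_{j+1}])$ for $E_j,E_{j+1}\in I$. The points $\cN(E_j)$ become equidistributed in $[0,1]$, so the two ends of $\cN(I)$ contribute $o(1)$, and
$$
G_L(s)=N^{-1}\sum_j(s_j-s)_++o(1).
$$
The sums on the right are convex functions of $s$ converging to a differentiable limit. Hence their right derivatives $-N^{-1}\#\{j:s_j>s\}$ converge to $-\cN_v(I)e^{-s}$.
\qed

\section{Examples and sharpness of the threshold}\label{sec:examples}

\subsection{Rotations and skew shifts}

For a rotation obeying \eqref{eq:dioph}, the conditions \USR\ and \DIV\ are immediate. The set $\{x:\dist(T^x0,0)\le r\}$ contains $0$ and is $cr^{-1/A_0}$-separated. So it has at most $CL^dr^{d/A_0}$ nonzero points in $\B_L$. This is \FCR, because $d/A_0>1$.

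The second condition in \eqref{eq:dioph} bounds the orbit average of $e^{2\pi i\langle n,\cdot\rangle}$, $n\ne0$, by $C\|n\|^C/L$. Approximating a Lipschitz function by its Fej\'er mean of degree $L^c$, with $c$ small, we obtain \EQD. By the Borel--Cantelli lemma, almost all frequencies satisfy both inequalities in \eqref{eq:dioph} with any $A_0>d/\nu$. For $\nu\ge2$ one can thus take $A_0<d$.

For the skew shift, $d=1$ and
$$
T^x\om=\big(\om_1+x\alpha,\ \om_2+x\om_1+\tfrac12x(x-1)\alpha\big).
$$
If $\dist(x\alpha,\DZ)\ge c|x|^{-A}$, then \USR\ and \DIV\ are again clear. Weyl's inequality bounds the orbit averages of the nontrivial characters by $C\|n\|^CL^{-c}$, uniformly in $\om$, and \EQD\ follows as before. For $x\ne0$, the second coordinate of $T^x\om-\om$ is uniformly distributed. Hence the sum in \FCR\ is at most
$$
2r\,\#\{0<|x|\le L:\ \dist(x\alpha,\DZ)\le r\}\le CLr^{1+1/A}.
$$

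\subsection{Strong coupling: Proof of Theorem \ref{thm:appl}}

We use the following results. In each of them, localization means pure point spectrum with exponentially decaying eigenfunctions.
\begin{enumerate}[\rm(a)]
\item Under the assumptions of part (A), with $\mu$-probability tending to $1$ as $g\to\infty$, the operator $H(gv,\om)$ is localized for a.e.\ $\om$ \cite[Theorem 1]{CS19}.
\item Let $d=1$, let $v$ be nonconstant and analytic, and let $g\ge g_0(v)$. Then the Lyapunov exponent is bounded away from zero for all rotations and energies \cite{B05b}. Consequently, $H(gv,\om)$ is localized for almost every frequency and phase; see \cite{BG00} and \cite[Chapter 10]{B05a}.
\item Let $v$ be nonconstant and analytic, and let $g\ge g_0(v,\eps)$. Then $H(gv,\om)$ is localized outside a set of frequencies and phases of measure at most $\eps$. For rotations with arbitrary $d$ and $\nu$, this is \cite[Theorem 1.1]{JLS20} and the first remark after it. For the skew shift, see \cite{BGS01} and \cite[Chapter 15]{B05a}.
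\end{enumerate}
Part (A) follows from (a) and Theorem \ref{thm:main}, applied to the law of $gv$.

For (B) and (C), note that $v$ is almost surely nonconstant. The set of $(\alpha,g,v,\om)$ for which the operator is localized is the projection of a Borel set, so it is measurable for the completed product measure. By ergodicity, its sections in $\om$ have measure $0$ or $1$ for a.e.\ $\alpha$. The conclusions of Theorem \ref{thm:main} reduce to countably many Borel conditions on $(\alpha,g,v)$. For a.e.\ $\alpha$ and every $g$, that theorem says that the hulls $v$ for which $gv$ is localized in $\DR$ but not Poissonian form a $\mu$-null set. By Fubini's theorem, for $\mu$-a.e.\ $v$ this happens only on a null set of $(\alpha,g)$. Now apply (b) and (c).
\qed

\subsection{Collapse of spacings: Proof of Theorem \ref{thm:sharp}}

By \eqref{eq:well}, there are $y_n\in\DZ^d\setminus\{0\}$ and radii $L_n$ such that, with $r_n=\dist(T^{y_n}0,0)$,
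$$
\|y_n\|/L_n\to0,\qquad L_n^d\,r_n\to0 .
$$
Fix $v$ as in Lemma \ref{lem:exhaust}. Translations are continuous in $L^1(\Om)$, so for every branch $\DP(K(v)\setminus T^{-y_n}K(v))\to0$. Pass to a subsequence along which these numbers are summable for each branch of the countable family. Then, for a.e.\ $\om$, only $o(N)$ sites $x\in\B_{L_n}$ have $T^x\om\in K(v)$ and $T^{x+y_n}\om\notin K(v)$.

Given $I$ and $\eps$, use the matching of Lemma \ref{lem:cube}. Join the eigenvalues matched with $\lam_i(v,T^x\om)\in I$ and $\lam_i(v,T^{x+y_n}\om)$, whenever both are defined. This produces a forest with at least $(\cN_v(I)-\eps-o(1))N$ edges. By \eqref{eq:lip}, each edge has length at most $Cr_n+O(L_n^{-\infty})=o(1/N)$. As vertices we take all $(\cN_v(I)+o(1))N$ eigenvalues within $1/N$ of $I$. The forest then has at most $(\eps+o(1))N$ components. For large $n$, no edge crosses a gap longer than $s/N$, so the number of such gaps is at most the number of components. Since $\eps$ is arbitrary, the theorem follows.
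\qed

\appendix
\section{Two finite-dimensional lemmas}

\subsection{Change of variables}

\begin{lemma}\label{lem:change}
Let $\tau>0$ be small enough in terms of $m$, and let $\Psi:\DR^m\to[0,1]$ be $\Lambda$-Lipschitz, $\Lambda\ge1$. Let $\Xi$ be a $\cC^2$ map from the $\tau$-neighborhood of $\supp\Psi$ to $\DR^m$. Assume that $\|D^2\Xi\|\le1/\tau$ there, and that $\|(D\Xi)^{-1}\|\le1/\tau$ on $\supp\Psi$. Let $\mathfrak g$ be the standard Gaussian density. Then the image of $\Psi\mathfrak g\,dt$ under $\Xi$ has a density which is bounded by $\tau^{-C_m}$ and is $\Lambda\tau^{-C_m}$-Lipschitz.
\end{lemma}

\begin{proof}
Take a partition of unity $\{\pi_i\}$ with $\Lip\pi_i\le C\tau^{-3}$, where $\pi_i$ is compactly supported in an open ball $U_i$ of radius $\tau^3$ and the balls have bounded overlap. If $U_i$ meets $\supp\Psi$, then $D\Xi$ varies on $U_i$ by at most $2\tau^2\le\tau/2$. Hence $\Xi$ is a diffeomorphism of $U_i$ onto an open set, and its inverse is $2/\tau$-Lipschitz. Its Jacobian $\mathcal J$ satisfies $|\mathcal J|\ge(\tau/2)^m$ and $|\nabla\ln|\mathcal J||\le C\tau^{-2}$.

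The image of $\pi_i\Psi\mathfrak g\,dt$ has the density $(\pi_i\Psi\mathfrak g/|\mathcal J|)\circ\Xi^{-1}$, which is compactly supported in $\Xi(U_i)$. Put $g_i=\sup_{U_i}(\mathfrak g+|\nabla\mathfrak g|)$. Extended by zero, this density is bounded by $C\tau^{-m}g_i$ and is $C\Lambda\tau^{-m-4}g_i$-Lipschitz. Finally, $\sum_ig_i\le C\tau^{-3m}$.
\end{proof}

\subsection{Approximate eigenvectors}

\begin{lemma}\label{lem:match}
Let $H$ be a Hermitian matrix and $\eps>0$. Suppose that the Gram matrix of the vectors $\phi_1,\dots,\phi_m$ differs from the identity by at most $1/2$ in norm, and that $\|(H-\lam_i)\phi_i\|\le\eps$ for real numbers $\lam_i$. Then the $\lam_i$ can be matched injectively with eigenvalues of $H$, counted with multiplicity, at distance at most $2\sqrt m\,\eps$.
\end{lemma}

\begin{proof}
For $X\subset\{1,\dots,m\}$, let $\Pi$ be the spectral projection of $H$ on the closed $2\sqrt m\,\eps$-neighborhood of $\{\lam_i:i\in X\}$. Then $\|(1-\Pi)\phi_i\|\le1/(2\sqrt m)$ for $i\in X$. If $\phi=\sum_{i\in X}c_i\phi_i$ and $\sum|c_i|^2=1$, it follows that $\|(1-\Pi)\phi\|\le1/2<\|\phi\|$. So the rank of $\Pi$ is at least $|X|$, and Hall's marriage theorem applies.
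\end{proof}

\begin{thebibliography}{99}

\bibitem{B05a} J. Bourgain, \emph{Green's function estimates for lattice Schr\"odinger operators and applications}, Ann. of Math. Stud. 158, Princeton Univ. Press, 2005.

\bibitem{B05b} J. Bourgain, \emph{Positivity and continuity of the Lyapounov exponent for shifts on $\DT^d$ with arbitrary frequency vector and real analytic potential}, J. Anal. Math. \textbf{96} (2005), 313--355.

\bibitem{BG00} J. Bourgain and M. Goldstein, \emph{On nonperturbative localization with quasi-periodic potential}, Ann. of Math. \textbf{152} (2000), 835--879.

\bibitem{BGS01} J. Bourgain, M. Goldstein and W. Schlag, \emph{Anderson localization for Schr\"odinger operators on $\DZ$ with potentials given by the skew-shift}, Comm. Math. Phys. \textbf{220} (2001), 583--621.

\bibitem{C11} V. Chulaevsky, \emph{Anderson localization for generic deterministic operators}, arXiv:1101.4892.

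\bibitem{C14} V. Chulaevsky, \emph{Uniform Anderson localization, unimodal eigenstates and simple spectra in a class of ``haarsh'' deterministic potentials}, arXiv:1307.7047.

\bibitem{C22} V. Chulaevsky, \emph{Non-local Minami-type estimates for a class of quasi-periodic media}, arXiv:2211.14535.

\bibitem{CS19} V. Chulaevsky and S. Sodin, \emph{Anderson localisation in stationary ensembles of quasiperiodic operators}, arXiv:1906.05752.

\bibitem{DS84} F. Delyon and B. Souillard, \emph{Remark on the continuity of the density of states of ergodic finite difference operators}, Comm. Math. Phys. \textbf{94} (1984), 289--291.

\bibitem{GK14} F. Germinet and F. Klopp, \emph{Spectral statistics for random Schr\"odinger operators in the localized regime}, J. Eur. Math. Soc. \textbf{16} (2014), 1967--2031.

\bibitem{JLS20} S. Jitomirskaya, W. Liu and Y. Shi, \emph{Anderson localization for multi-frequency quasi-periodic operators on $\DZ^d$}, Geom. Funct. Anal. \textbf{30} (2020), 457--481; arXiv:1908.03805.

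\bibitem{KN07} R. Killip and F. Nakano, \emph{Eigenfunction statistics in the localized Anderson model}, Ann. Henri Poincar\'e \textbf{8} (2007), 27--36.

\bibitem{KM06} A. Klein and S. Molchanov, \emph{Simplicity of eigenvalues in the Anderson model}, J. Stat. Phys. \textbf{122} (2006), 95--99.

\bibitem{Kl13} F. Klopp, \emph{Asymptotic ergodicity of the eigenvalues of random operators in the localized phase}, Probab. Theory Related Fields \textbf{155} (2013), 867--909.

\bibitem{Kr12a} H. Kr\"uger, \emph{Orthogonal polynomials on the unit circle with Verblunsky coefficients defined by the skew-shift}, arXiv:1111.4019.

\bibitem{Kr12b} H. Kr\"uger, \emph{Concentration of eigenvalues for skew-shift Schr\"odinger operators}, J. Stat. Phys. \textbf{149} (2012), doi:10.1007/s10955-012-0650-3.

\bibitem{Maj92} P. Major, \emph{Poisson law for the number of lattice points in a random strip with finite area}, Probab. Theory Related Fields \textbf{92} (1992), 423--464.

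\bibitem{Min96} N. Minami, \emph{Local fluctuation of the spectrum of a multidimensional Anderson tight binding model}, Comm. Math. Phys. \textbf{177} (1996), 709--725.

\bibitem{Mol81} S. A. Molchanov, \emph{The local structure of the spectrum of the one-dimensional Schr\"odinger operator}, Comm. Math. Phys. \textbf{78} (1981), 429--446.

\bibitem{PS96} Y. Peres and B. Solomyak, \emph{Absolute continuity of Bernoulli convolutions, a simple proof}, Math. Res. Lett. \textbf{3} (1996), 231--239.

\bibitem{Sin91} Ya. G. Sinai, \emph{Poisson distribution in a geometric problem}, Adv. Soviet Math. \textbf{3} (1991), 199--214.

\end{thebibliography}
\end{document}
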